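# Scalar curvature controls Ricci curvature along noncollapsed Kähler–Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact Kähler–Ricci flow with bounded scalar curvature and entropy has Ricci curvature bounded in $L^p$ for every $p<\infty$, and uniformly Lipschitz scalar curvature. For the Fano flow this gives, in all dimensions, the integral Ricci estimate assumed in the regularity theory of Tian and Zhang, previously known for $p\le4$. At every finite-time singularity it gives $|\mathrm{Ric}|\le (T-t)^{-1-o(1)}$. In complex dimension two the Ricci curvature is bounded, so it is bounded along the normalized flow on every minimal surface of general type. The main tool is a new estimate for the exterior derivative of solutions of the heat equation on $1$-forms, valid on any closed Ricci flow.

## 1. Introduction

Much is now known about scalar curvature along the Kähler–Ricci flow. It is bounded along the normalized flow on Fano manifolds (Perelman, see [SeT]), on minimal manifolds of general type [Z], and whenever $K_X$ is semi-ample [ST]. In the last case Jian [J] proved that it converges away from the singular fibres; see also [R1]. He also asked whether $R\le C/(T-t)$ at every finite-time singularity. This was recently proved by Jian and Song [JS1].

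The Ricci curvature, which is the velocity of the metric and the quantity required by Cheeger–Colding theory, is much less understood. To my knowledge the best previous results, in complex dimension $n$, are the following.

* Tian and Z. L. Zhang [TZ1] built a regularity theory for the Fano flow under the assumption that $\int|\mathrm{Ric}|^p\le C$ for some $p>n$. They called its verification the central issue, and proved it for $p=4$, which covers $n\le3$. They also proved an $L^4$ estimate on minimal models [TZ2]. The later proofs of the Hamilton–Tian conjecture [CW, B18] avoid this assumption.
* For Ricci flows with bounded scalar curvature and entropy, $|\mathrm{Ric}|\le C r_{\rm Rm}^{-1}$, where $r_{\rm Rm}$ is the curvature radius [W12, BZ]. By [B18] this gives local $L^p$ bounds for $p<4$.
* Pointwise Ricci bounds hold away from the singular fibres when $K_X$ is semi-ample [HLT]. Finite-time singularities on surfaces are of Type I [CHM, R2], but this fails in higher dimensions [LTZ].

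We write the flow as $\partial_tg=-2\,\mathrm{Ric}$ and assume $n\ge2$. Let $\mathcal F(n,A)$ be the class of Kähler–Ricci flows $(X,g_t)_{t\in[-2,0]}$ on compact complex $n$-manifolds with
$$|R|\le A\ \text{ on }X\times[-2,0],\qquad \mu[g_{-2},\tau]\ge-A\ \text{ for }0<\tau\le4 .$$
Here $\mu$ is Perelman's entropy. Let $r_{\rm Rm}(x,t)$ be the supremum of all $r\le1$ such that $|\mathrm{Rm}|(\cdot,t)<r^{-2}$ on the $g_t$-ball $B(x,t,r)$.

**Theorem A.** *There is $C=C(n,A)$ such that every flow in $\mathcal F(n,A)$ satisfies the following for all $(x,t)\in X\times[-1,0]$.*

1. $|\mathrm{Ric}|(x,t)\le C\exp\Big(3\sqrt{A\log(1/r_{\rm Rm}(x,t))}\Big)$.
2. $\int_{B(x,t,1)}\exp\big((\log_+|\mathrm{Ric}|)^2/(4A)\big)\,dg_t\le C$. *In particular, $\int_{B(x,t,1)}|\mathrm{Ric}|^p\,dg_t\le C(n,A,p)$ for every $p<\infty$.*
3. $|\nabla R|(x,t)\le C$.
4. *If $n=2$, then $|\mathrm{Ric}|(x,t)\le C$.*

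No polarization or Ricci potential is assumed. There are two global consequences.

**Theorem B.** *Let $\omega(t)$, $t\ge0$, solve either*

* *$\partial_t\omega=-\mathrm{Ric}(\omega)+\omega$ in $2\pi c_1(X)$ on a Fano manifold, or*
* *$\partial_t\omega=-\mathrm{Ric}(\omega)-\omega$, from any Kähler metric, on a compact Kähler manifold with $K_X$ nef and big.*

*Then for every $p<\infty$,*
$$\sup_{t\ge0}\int_X|\mathrm{Ric}|^p\,\omega(t)^n<\infty,\qquad \sup_{X\times[0,\infty)}|\nabla R|<\infty .$$
*If $n=2$, the Ricci curvature is uniformly bounded. In the second case, for all $n$, $\|\mathrm{Ric}(\omega)+\omega\|_{L^p(X,\omega(t))}\to0$ for every $p<\infty$, and $\|\mathrm{tr}_\omega\mathrm{Ric}(\omega)+n\|_{C^1(X,\omega(t))}\to0$.*

The range $p<\infty$ in the convergence statement is optimal. If $K_X$ is not ample, there is a curve on which $\mathrm{Ric}(\omega)$ integrates to zero, so $\mathrm{Ric}(\omega)+\omega$ cannot tend to zero uniformly.

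**Theorem C.** *Let $g_t$, $t\in[0,T)$, be any compact Kähler–Ricci flow with maximal time $T<\infty$. Then*
$$|\mathrm{Ric}|\le\frac{C}{T-t}\,e^{C\sqrt{|\log(T-t)|}},\qquad |\nabla R|\le\frac{C}{(T-t)^{3/2}} .$$
*Moreover, for every $p<\infty$ and every ball $B=B(x,t,\sqrt{T-t})$,*
$$\Big(\frac1{|B|}\int_B|\mathrm{Ric}|^p\,dg_t\Big)^{1/p}\le\frac{C_p}{T-t}.$$

Theorem C uses the recent preprints [JS1, JS2]; Theorems A and B do not. We do not prove a uniform pointwise Ricci bound when $n\ge3$, and we do not treat the collapsing immortal flows with $0<\mathrm{Kod}(X)<n$.

**Method.** Let $\alpha$ solve the Hodge heat equation on $1$-forms along a Ricci flow. The value of $d\alpha$ at a point is the pairing of $\alpha$, at any earlier time, with a vector field $Y$ that is divergence-free for the conjugate heat measure. Korn's identity gives such fields a sharp spectral gap, up to an error controlled by Perelman's entropy. Hence $d\alpha$ is almost bounded, although ordinary parabolic estimates give only $|\nabla\alpha|\le Cr_{\rm Rm}^{-1}$ (§3). In the Kähler case we produce a bounded local primitive of the Ricci form from the heat flow of an almost parallel section of $K_X^{\otimes k}$ (§4), and apply the estimate to it (§5).

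The spectral gap is a parabolic counterpart of the gap for harmonic $1$-forms on Ricci-flat cones in Cheeger–Tian [CT] and Hein–Sun [HS]. Chiu [Ch] used that gap, working modulo exact forms, to prove a Liouville theorem. Weighted Korn identities appear for shrinkers in [CM]. The use of tensor powers to remove holonomy follows Donaldson–Sun [DS].

## 2. Notation and known results

Consider a closed Ricci flow of real dimension $m$. Write $\Box=\partial_t-\Delta$, let $P_{s,t}$ be the heat propagator, and let $K(x,t;y,s)$ be its kernel. Given a base point $(x,0)$, put $\tau=-t$ and
$$d\nu_\tau=K(x,0;\cdot,-\tau)\,dg_{-\tau}=(4\pi\tau)^{-m/2}e^{-f}dg_{-\tau}.$$
These are probability measures. We write $\|\cdot\|_{p,\tau}$ for the $L^p(\nu_\tau)$ norm. Duhamel's formula reads
$$u(x,0)=\int u\,d\nu_\tau+\int_0^\tau\!\!\int\Box u\,d\nu_s\,ds.\tag{2.1}$$

On $1$-forms let $\mathcal D=\partial_t+dd^*+d^*d=\partial_t-\Delta+\mathrm{Ric}$. If $\mathcal D\alpha=0$, then $\Box|\alpha|^2=-2|\nabla\alpha|^2$, so $|\alpha_t|\le P_{s,t}|\alpha_s|$. Since $\mathcal Dd=d\,\Box$, we have $|\nabla P_{s,t}h|\le P_{s,t}|\nabla h|$. Applying (2.1) to $(P_{-\tau,t}h)^2$ then gives
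$$|\nabla P_{-\tau,0}h|(x)\le(2\tau)^{-1/2}\|h\|_{2,\tau}.\tag{2.2}$$

Two further facts hold on every closed Ricci flow.

**(F1)** [P] Put $S=\mathrm{Ric}+\nabla^2f-g/(2\tau)$. The entropy $\mathcal W(\tau)=\mathcal W[g_{-\tau},f,\tau]$ satisfies $\mu[g_{-\tau},\tau]\le\mathcal W(\tau)\le0$ and $\mathcal W'(\tau)=-2\tau\|S\|_{2,\tau}^2$.

**(F2)** [HN] For smooth $u$, $\mathrm{Var}_{\nu_\tau}(u)\le2\tau\|\nabla u\|_{2,\tau}^2$ and $\mathrm{Ent}_{\nu_\tau}(u^2)\le4\tau\|\nabla u\|^2_{2,\tau}$.

The next three facts hold for flows in $\mathcal F(n,A)$ at times in $[-1,0]$, with $c,C$ depending only on $n,A$. For (F3) and (F4) see [BZ] and [B18, §3].

**(F3)** $cs^{2n}\le|B(x,t,s)|\le Cs^{2n}$ for $s\le1$, and $K(x,t;y,t')\le C(t-t')^{-n}\exp\big(-c\,d_{t'}(x,y)^2/(t-t')\big)$.

**(F4)** If $r=c\,r_{\rm Rm}(x,t)$, then $|\mathrm{Rm}|\le r^{-2}$ on $B(x,t,r)\times[t-r^2,t]$.

**(F5)** [B18, Theorem 1.7] $\int_{B(x,t,1)}r_{\rm Rm}^{-3}\,dg_t\le C$.

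By (F3), a ball of radius $D$ is covered by $Ce^{CD}$ unit balls. Summing the Gaussian bound over these gives
$$\|h\|_{p,\tau}\le C\tau^{-n/p}\sup_y\|h\|_{L^p(B(y,-\tau,1))},\qquad0<\tau\le1.\tag{2.3}$$

Finally, by the monotonicity of $\mu$, the class $\mathcal F(n,A)$ is preserved by the rescalings
$$g_t\longmapsto\lambda^{-2}g_{t_0+\lambda^2t},\qquad t_0\in[-1,0],\quad 0<\lambda\le\tfrac12 .\tag{2.4}$$
The rescaled flow has $|R|\le A\lambda^2$.

## 3. The estimate for one-forms

This section uses neither the Kähler condition nor a scalar curvature bound.

**Theorem 3.1.** *Let $(M^m,g_t)_{t\in[-1,0]}$ be a closed Ricci flow with $\mu[g_{-1},1]\ge-A$. Suppose $|\mathrm{Rm}|\le r^{-2}$ on $B(x,0,r)\times[-r^2,0]$, where $r\le1$. Let $\xi\in\Lambda^2T_xM$ have unit length at time $0$. Then there are vector fields $Y_\tau$, $0<\tau\le1$, such that $\int dh(Y_\tau)\,d\nu_\tau=0$ for all smooth functions $h$, and*
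$$d\alpha_0(\xi)=\int\alpha(Y_1)\,d\nu_1+\int_0^1\!\!\int(\mathcal D\alpha)(Y_\tau)\,d\nu_\tau\,d\tau\tag{3.1}$$
*for every smooth family of $1$-forms $\alpha_t$, $t\in[-1,0]$. They satisfy*
$$\|Y_\tau\|_{4,\tau}\le C(m)\,\tau^{-1/2}\exp\big(3\sqrt{A\log(1/r)}\big).\tag{3.2}$$

*Proof.* **Step 1: the dual solution.** Given a $1$-form at time $-\tau$, solve $\mathcal D\alpha=0$ up to time $0$. The heat kernel of $\mathcal D$ is smooth, so there is a smooth vector field $Z_\tau$, depending smoothly on $\tau$, with
$$d\alpha_0(\xi)=\int\alpha_{-\tau}(Z_\tau)\,dg_{-\tau}.$$
Put $Y=Z/K$, where $K=K(x,0;\cdot,-\tau)$. Then (3.1) is Duhamel's formula for $\mathcal D$. Exact forms remain exact under the evolution, so $\mathrm{div}\,Z=0$. Equivalently,
$$\mathrm{div}_fY:=\mathrm{div}\,Y-\langle\nabla f,Y\rangle=0 .$$

The field $Z$ solves the adjoint equation $\partial_\tau Z=\Delta Z-\mathrm{Ric}(Z)-RZ$, while $\partial_\tau K=\Delta K-RK$. With $\mathcal L=\partial_\tau-\Delta+2\nabla_{\nabla f}$, we get $\mathcal LY=-\mathrm{Ric}(Y)$. Since $\partial_\tau g=2\,\mathrm{Ric}$, this gives the first of the identities
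$$\mathcal L|Y|^2=-2|\nabla Y|^2,\qquad \frac d{d\tau}\int\phi\,d\nu_\tau=\int\mathcal L\phi\,d\nu_\tau.\tag{3.3}$$
The second holds for every smooth function $\phi$, by integration by parts.

**Step 2: scales below $r$.** We claim that
$$\tau\|Y_\tau\|_{2,\tau}^2\le C(m)\qquad\text{for }\tau\le r^2.\tag{3.4}$$
Let $\mathcal D\alpha=0$ on $[-\tau,0]$ with $\|\alpha\|_{2,\tau}=1$. By duality we must show that $|d\alpha|(x,0)\le C\tau^{-1/2}$.

Shi's estimates and interior parabolic estimates, applied after pulling back by the exponential map, give
$$|\nabla\alpha|(x,0)\le C\tau^{-1/2}\sup_Q|\alpha|,\qquad Q=B(x,0,\sqrt\tau/2)\times[-\tau/2,0].$$
So fix $(y,t)\in Q$. Note that $d_t(x,y)\le C\sqrt\tau$.

Let $v$ solve the heat equation with $v(\cdot,t)=d_t(x,\cdot)$. Then $|\nabla v|\le1$, and the same interior estimate for $dv$ gives $|\partial_sv|(x,s)\le C(s-t)^{-1/2}$. Hence $\int d_t(x,\cdot)\,d\nu_{-t}=v(x,0)\le C\sqrt\tau$. The function $V=P_{-\tau,t}|\alpha_{-\tau}|^2$ has $\nu_{-t}$-integral $1$. By Markov's inequality there is a point $z$ with $V(z)\le2$ and $d_t(y,z)\le C\sqrt\tau$.

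We now use F.-Y. Wang's Harnack argument [Wa]. Let $u_s=P_{-\tau,s}|\alpha_{-\tau}|$, and let $\gamma:[-\tau,t]\to M$ be a minimal $g_t$-geodesic from $z$ to $y$. Then $\phi(s)=P_{s,t}(u_s^2)(\gamma(s))$ satisfies
$$\phi'\le P_{s,t}\big(-2|\nabla u_s|^2+2|\dot\gamma|\,u_s|\nabla u_s|\big)\le\tfrac12|\dot\gamma|^2\phi .$$
Therefore $|\alpha|^2(y,t)\le\phi(t)\le V(z)e^{d_t(y,z)^2/\tau}\le C$. This proves (3.4).

**Step 3: hypercontractivity.** We claim that
$$\|Y_\tau\|_{4,\tau}\le\|Y_{\tau/3}\|_{2,\tau/3}.\tag{3.5}$$
This is Gross's argument; the version for the forward heat equation is in [B20]. By (3.3) and Kato's inequality, $u=(|Y|^2+\varepsilon)^{1/2}$ satisfies $\mathcal Lu\le0$. For $p=p(\tau)=1+\tau/\tau_0$, it follows that
$$\frac d{d\tau}\log\|u\|_{p,\tau}\le\frac{p'\,\mathrm{Ent}_{\nu_\tau}(u^p)-4(p-1)\|\nabla u^{p/2}\|_{2,\tau}^2}{p^2\int u^p\,d\nu_\tau}.$$
The right side is nonpositive by (F2), since $\tau p'=p-1$. Integrate from $\tau_0$ to $3\tau_0$ and let $\varepsilon\to0$.

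**Step 4: Korn's identity.** Integrate by parts, commute derivatives, and use $\mathrm{div}_fY=0$:
$$\int\nabla_iY_j\nabla_jY_i\,d\nu_\tau=-\int Y_j\big(\nabla_j\mathrm{div}_fY+(R_{ij}+\nabla_i\nabla_jf)Y_i\big)d\nu_\tau=-\int(\mathrm{Ric}+\nabla^2f)(Y,Y)\,d\nu_\tau.$$
Since $|\nabla Y|^2+\nabla_iY_j\nabla_jY_i\ge0$, we obtain
$$\|\nabla Y\|_{2,\tau}^2\ge\frac1{2\tau}\|Y\|^2_{2,\tau}+\int S(Y,Y)\,d\nu_\tau .$$
Put $N(\tau)=\tau\|Y_\tau\|_{2,\tau}^2$. By (3.3) and (3.5),
$$N'(\tau)\le-2\tau\int S(Y,Y)\,d\nu_\tau\le2\tau\|S\|_{2,\tau}\|Y\|_{4,\tau}^2\le6\|S\|_{2,\tau}\,N(\tau/3).$$
Apply Gronwall's lemma to $\sup_{(0,\tau]}N$, starting from (3.4). This yields
$$N\le C\exp\Big(6\int_{r^2}^1\|S\|_{2,\tau}\,d\tau\Big)\qquad\text{on }(0,1].$$
By (F1) and Cauchy–Schwarz,
$$\int_{r^2}^1\|S\|_{2,\tau}\,d\tau\le\Big(\int_{r^2}^1\tau\|S\|_{2,\tau}^2\,d\tau\Big)^{1/2}\big(2\log(1/r)\big)^{1/2}\le\sqrt{A\log(1/r)} .$$
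One more application of (3.5) gives (3.2). ∎

## 4. An almost parallel pluricanonical section

In §§4–6, constants depend only on $n$ and $A$ unless stated otherwise. We write $\rho=\mathrm{Ric}(J\cdot,\cdot)$ for the Ricci form. Powers of $K_X$ carry the metric and connection induced by $g_t$.

**Lemma 4.1.** *There are $k_0,\Lambda,\varepsilon_0>0$ with the following property. Let a flow in $\mathcal F(n,A)$ satisfy $|R|\le\varepsilon^2\le\varepsilon_0^2$, and let $x\in X$. Then for some $1\le k\le k_0$ there is a smooth section $\sigma_{-1}$ of $K_X^{\otimes k}$ such that, at time $-1$,*
$$|\sigma_{-1}|\le1,\qquad|\nabla\sigma_{-1}|\le\Lambda,\qquad\int\big(1-|\sigma_{-1}|^2+|\nabla\sigma_{-1}|^2\big)\,d\nu_1\le\tfrac1{20}.$$

*Proof.* We work at time $-1$. The function $r_{\rm Rm}$ is $1$-Lipschitz. For $D\ge1$ and $0<s<\frac14$, set
$$\zeta=\min\big\{1,\ (D+1-d(x,\cdot))_+,\ (s^{-1}r_{\rm Rm}-1)_+\big\}.$$
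By (F5), the set $\{r_{\rm Rm}\le2s\}\cap B(x,D+1)$ has volume at most $C(D)s^3$. Since $d\nu_1\le C\,dg$,
$$\int(1-\zeta^2+|\nabla\zeta|^2)\,d\nu_1\le2\nu_1\big(X\setminus B(x,D)\big)+C(D)s.$$
Using (F3), fix $D$ and then $s$ so that this is at most $\frac1{100}$.

Near $\Omega=\mathrm{supp}\,\zeta$ the curvature is bounded. By (F3), the injectivity radius there is bounded below. So we can cover $\Omega$ by a bounded number of strongly convex balls $U_i$, of a fixed radius, on which $r_{\rm Rm}\ge s/2$. We can also choose functions $\phi_i\ge0$ supported in $U_i$, with $\sum\phi_i=1$ near $\Omega$ and $\sum|\nabla\phi_i|\le C$.

By (F4) and Shi's estimates, all space and time derivatives of $R$ are bounded on backward parabolic neighbourhoods, of definite size, of the points of $U_i$. Interpolate these bounds with $|R|\le\varepsilon^2$ and use $2|\mathrm{Ric}|^2=\Box R$. We get $|\mathrm{Ric}|\le\Psi$ on $U_i$, where $\Psi=\Psi(\varepsilon)\to0$ as $\varepsilon\to0$.

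Radial parallel transport now gives unit sections $e_i$ of $K_X|_{U_i}$ with $|\nabla e_i|\le C\Psi$. The overlaps are convex, so $|e_i-c_{ij}e_j|\le C\Psi$ on $U_i\cap U_j$ for constants $c_{ij}\in S^1$. Given $\eta>0$, Dirichlet's approximation theorem provides $1\le k\le k_0(\eta,n,A)$ with $|c_{ij}^k-1|\le\eta$ for all $i,j$.

Let $e=\sum\phi_ie_i^{\otimes k}$. On $\Omega\cap U_j$,
$$\nabla e=\sum_i d\phi_i\otimes(e_i^{\otimes k}-e_j^{\otimes k})+\sum_i\phi_i\nabla e_i^{\otimes k}.$$
Hence on $\Omega$ we have $|e|\le1$ and $1-|e|+|\nabla e|\le C(\eta+k_0\Psi)$, with $C$ independent of $\eta$ and $\varepsilon$. Choose $\eta$ small, and then $\varepsilon_0$ small. A smooth approximation of the Lipschitz section $\zeta e$ has the required properties. ∎

We next evolve this section. In holomorphic coordinates let $e=(dz^1\wedge\dots\wedge dz^n)^{\otimes k}$ and $\hat e=e/|e|_{g_t}$. The transition functions between the unitary frames $\hat e$ do not depend on $t$. We use these frames to identify the bundles $(K_X^{\otimes k},|\cdot|_{g_t})$ with one fixed Hermitian line bundle.

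In the frame $\hat e$ the connection is $d+i\beta$, where $i\beta=(\partial-\bar\partial)\log|e|$. Along the flow $\Box\log\det(g_{j\bar l})=0$, so $\Box\log|e|=0$. The Kähler identities then give
$$d\beta=k\rho,\qquad d^*\beta=0,\qquad\mathcal D\beta=0.\tag{4.1}$$
Let $\sigma$ solve $\partial_t\sigma=-\nabla^*\nabla\sigma$ on $X\times[-1,0]$ with initial value $\sigma_{-1}$, and put $q=1-|\sigma|^2$.

**Lemma 4.2.** *If $\varepsilon=\varepsilon(n,A)$ is small enough, then $0\le q\le1$, $|\nabla\sigma|^2\le2\Lambda^2$, and*
$$q(x,0)\le\tfrac14,\qquad\nu_\tau\big(\{q\ge\tfrac12\}\big)\le C\tau,\qquad\int_0^1\|\nabla^2\sigma\|_{2,\tau}^2\,d\tau\le\Lambda^2 .$$

*Proof.* We have $\Box q=2|\nabla\sigma|^2$, so $q\ge0$. Commuting derivatives gives
$$\nabla_j\Delta\sigma=\Delta\nabla_j\sigma-R_{jl}\nabla_l\sigma+2ik\rho_{jl}\nabla_l\sigma+ik(\nabla_l\rho_{jl})\sigma .$$
Also $\partial_t\nabla_j\sigma=\nabla_j\Delta\sigma+i(\partial_t\beta_j)\sigma$, and $\partial_t\beta_j=-k\nabla_l\rho_{jl}$ by (4.1). The terms containing $\nabla\rho$ cancel, so
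$$\Box|\nabla\sigma|^2\le-2|\nabla^2\sigma|^2+4k|\mathrm{Ric}||\nabla\sigma|^2.\tag{4.2}$$

Apply Duhamel's formula to $\Box R=2|\mathrm{Ric}|^2$ at any point $(y,t)$. It gives $\int_{-1}^tP_{s,t}|\mathrm{Ric}|^2(y)\,ds\le\varepsilon^2$, and therefore
$$\int_{-1}^tP_{s,t}|\mathrm{Ric}|(y)\,ds\le\varepsilon.$$
Let $G=\max_{X\times[-1,0]}|\nabla\sigma|^2$. By (4.2), $G\le\Lambda^2+4k\varepsilon G$. Thus $G\le2\Lambda^2$ once $8k_0\varepsilon\le1$.

Integrating (4.2) against $d\nu_\tau\,d\tau$ gives the bound on $\nabla^2\sigma$. It also gives $\|\nabla\sigma\|^2_{2,\tau}\le\|\nabla\sigma\|_{2,1}^2+8k\Lambda^2\varepsilon$. By (2.1) and Lemma 4.1, for small $\varepsilon$,
$$q(x,0)=\int q\,d\nu_1+2\int_0^1\|\nabla\sigma\|_{2,\tau}^2\,d\tau\le\tfrac1{10}+16k_0\Lambda^2\varepsilon\le\tfrac14 .$$
Finally, $\int q\,d\nu_\tau\le q(x,0)\le\frac14$, and $\mathrm{Var}_{\nu_\tau}(q)\le C\tau$ by (F2). Chebyshev's inequality gives the remaining bound. ∎

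## 5. Proof of Theorem A, parts 1–3

**Part 1.** Rescale by (2.4) with a fixed small $\lambda$. This does not decrease $r_{\rm Rm}$. So we may assume that $t=0$ and that Lemma 4.2 applies.

Where $\sigma\ne0$, define
$$a=\mathrm{Im}(\nabla\sigma/\sigma),\qquad b=2\langle d\log|\sigma|,a\rangle .$$
Locally $\sigma=|\sigma|e^{i\theta}\hat e$ and $a=d\theta+\beta$. The imaginary part of the equation for $\sigma$ is $\partial_t\theta=\mathrm{div}\,a+b$. By (4.1) this says $\Box\theta=b$. Hence
$$da=k\rho,\qquad\mathcal Da=db.\tag{5.1}$$

Let $\chi=\psi(q)$, where $\psi$ is a fixed smooth function equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$. Then $\alpha=\chi a$ is a smooth $1$-form on all of $X$ with $|\alpha|\le C$, and $d\alpha=k\rho$ at $(x,0)$. Moreover,
$$\mathcal D\alpha=d(\chi b)+F,\qquad F=-b\,d\chi+(\Box\chi)a-2\nabla_{\nabla\chi}a .$$
Here $\Box\chi=2\psi'|\nabla\sigma|^2-\psi''|\nabla q|^2$ is bounded. So $|F|\le C(1+|\nabla^2\sigma|)$, and $F$ is supported in $\{q\ge\frac12\}$.

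Apply Theorem 3.1 with the radius $r=c\,r_{\rm Rm}(x,0)$ from (F4), and write $\mathcal E=\exp\big(3\sqrt{A\log(1/r)}\big)$. The exact term $d(\chi b)$ contributes nothing to (3.1). By Hölder's inequality and Lemma 4.2,
$$\begin{aligned}k|\rho(\xi)|&\le C\|Y_1\|_{4,1}+\int_0^1\|F\|_{2,\tau}\,\|Y_\tau\|_{4,\tau}\,\nu_\tau(\{q\ge\tfrac12\})^{1/4}\,d\tau\\&\le C\mathcal E\Big(1+\int_0^1\tau^{-1/4}\|F\|_{2,\tau}\,d\tau\Big)\le C\mathcal E.\end{aligned}$$
The last step is Cauchy–Schwarz in $\tau$. Since $\xi$ is arbitrary and the factor $c$ changes $\mathcal E$ by a bounded factor, part 1 follows.

Since $|\sigma|^2(x,0)\ge\frac34$ and $|\nabla\sigma|\le C$, equation (5.1) also shows that, for every flow in $\mathcal F(n,A)$,
$$\rho\ \text{ is exact on }B(x,t,c).\tag{5.2}$$

**Part 2.** By part 1, $(\log_+|\mathrm{Ric}|)^2\le C+12A\log(1/r_{\rm Rm})$. So the integrand is at most $Cr_{\rm Rm}^{-3}$, and (F5) applies.

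**Part 3.** For a function $h$ on $X\times[-1,0]$, put $[h]=\sup_{y,t}\|h(\cdot,t)\|_{L^{4n}(B(y,t,1))}$. By (2.3), $\|h\|_{2,\tau}\le C\tau^{-1/4}[h]$. Duhamel's formula and (2.2) give
$$(|h|+|\nabla h|)(x,0)\le C[h]+C\int_0^1\tau^{-3/4}[\Box h]\,d\tau\le C\big([h]+[\Box h]\big).\tag{5.3}$$
Take $h=R$. Then $\Box h=2|\mathrm{Ric}|^2$, and part 2 bounds the right side. Other times follow by (2.4). ∎

## 6. Proof of Theorem A, part 4

Let $n=2$. We work on the time-$0$ slice and fix $x$. The proof is a neck analysis in the tradition of [U, BKN]. Its new inputs are parts 1–3 and (5.2).

Fix $r_0=r_0(A)\le\frac1{10}$ such that $\rho=da$ on $B(x,10r_0)$ for some $1$-form $a$. Put
$$r_j=2^{-j}r_0,\qquad \mathcal A_j=\{r_j/2\le d(x,\cdot)\le2r_j\},$$
$$E_j=r_j^{-2}\|\rho\|_{L^2(B(x,r_j))},\qquad u_j=\sup_{\mathcal A_j}|\rho| .$$
Then $E_0\le C$ and $E_{j+1}\le4E_j$. It suffices to bound $E_j$ uniformly in $j$.

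Call $j\ge2$ *$\delta$-good* if there are a finite group $\Gamma\subset O(4)$ acting freely on $S^3$ and an embedding $\Phi:\{\delta<|z|<\delta^{-1}\}/\Gamma\to X$ such that:

* $r_j^{-2}\Phi^*g$ is $\delta$-close to the flat metric in the scale-invariant $C^3$ norm;
* $|d(x,\Phi(z))-r_j|z||\le\delta r_j|z|$;
* the image of $\Phi$ contains $\{2\delta r_j\le d(x,\cdot)\le r_j/(2\delta)\}$.

By (F3), the order of $\Gamma$ is bounded.

**Lemma 6.1.** *At most $N(A,\delta)$ indices $j\ge0$ are not $\delta$-good.*

*Proof.* The Petersen–Wei comparison theorem [PW] states, in real dimension $4$, that
$$\frac d{ds}\big(s^{-4}|B(x,s)|\big)^{1/8}\le C\Big(s^{-4}\int_{B(x,s)}|\mathrm{Ric}|^4\Big)^{1/8}.$$
By part 2 and (F3), $v(s)=(s^{-4}|B(x,s)|)^{1/8}-Cs^{1/2}$ is therefore nonincreasing and bounded on $(0,1]$. So it suffices to find $L=L(A,\delta)$ such that $j$ is $\delta$-good whenever $j\ge L$ and $v(r_{j+L})-v(r_{j-L})\le1/L$.

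Suppose not. Take counterexamples with $L\to\infty$, and rescale so that $r_j=1$. The scalar curvatures of the rescaled flows tend to zero. By [B18, Theorem 1.4], a subsequence of the pointed slices converges to a space with the following properties. Its regular part is connected and Ricci-flat, and consists exactly of the points of Euclidean volume density. The convergence is smooth there. The singular set has Minkowski codimension at least four.

Along this sequence $\mathrm{Ric}\to0$ in $L^4_{\rm loc}$, and the volume ratios at the base point converge to a constant independent of the radius. By the volume cone theorem ([TZ1, §2]; see also [B17]), the limit is a metric cone with vertex at the base point.

Its singular set is dilation invariant and has dimension zero, so it is contained in the vertex. The link is thus a connected Einstein $3$-manifold with $\mathrm{Ric}=2g$, that is, some $S^3/\Gamma$. Smooth convergence shows that $j$ is eventually $\delta$-good, a contradiction. ∎

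Below, $C$ is independent of $\delta\le\delta_0(A)$. If $j$ is good, then $r_{\rm Rm}\ge cr_j$ on $\{r_j/4\le d(x,\cdot)\le4r_j\}$. So $|\nabla^l\mathrm{Rm}|\le C_lr_j^{-2-l}$ there, by (F4) and Shi's estimates. Interpolating with $|\mathrm{Ric}|\le Cr_j^{-1}$ and $|\nabla R|\le C$ gives
$$r_j^3|\nabla\mathrm{Ric}|+r_j^2|\nabla^2R|\le Cr_j^{1/2}\quad\text{on }\{r_j/3\le d(x,\cdot)\le3r_j\}.\tag{6.1}$$
Since $d\rho=0$ and $d^*\rho$ is a constant multiple of $JdR$, elliptic estimates yield
$$u_j+r_j\sup_{\mathcal A_j}|\nabla\rho|\le C(E_{j-2}+1).\tag{6.2}$$

**Lemma 6.2.** *Let $j_0,\dots,j_1$ be $\delta$-good, with $\delta\le\delta_0(A)$ small, and set $w_j=2^{-(j-j_0)/2}+2^{-(j_1-j)/2}$. Let $\Theta$ be a $2$-form with values in $T^*X$ or $\Lambda^2T^*X$, let $p\in\{1,2\}$, and put*
$$\Theta_j=r_j^p\sup_{\mathcal A_j}|\Theta|,\qquad H_j=r_j^{p+1}\sup_{\mathcal A_j}\big(|d^\nabla\Theta|+|(d^\nabla)^*\Theta|\big).$$
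*If $\Theta_j\le b$ and $H_j\le bw_j$ for $j_0\le j\le j_1$, then $\Theta_j\le Cbw_j$ for these $j$.*

*Proof.* We first show that there are $L$ and $\delta_0$ such that every $\delta_0$-good $j$ satisfies
$$\Theta_j\le\tfrac12\max_{|i-j|\le L}2^{-|i-j|/2}\Theta_i+L\max_{|i-j|\le L}H_i.\tag{6.3}$$
Otherwise take counterexamples with $L\to\infty$ and $\delta_0\to0$. Normalize so that $r_j=\Theta_j=1$, and lift to $\mathbb R^4\setminus\{0\}$. By elliptic estimates, a subsequence converges locally uniformly to a nonzero limit.

The components of the limit are closed and coclosed $2$-forms. They are $O(|z|^{-5/2})$ at the origin and $O(|z|^{-1/2})$ at infinity. Since $\frac52<3$, a cutoff argument shows that they are closed and coclosed as distributions on $\mathbb R^4$. They are therefore harmonic, and they decay, so they vanish. This contradiction proves (6.3).

Now let $j$ maximize $\Theta_j/w_j$. If $j$ is within $L$ of an endpoint, the maximum is at most $2^{L/2}b$. Otherwise (6.3) and the inequality $w_i\le2^{|i-j|/2}w_j$ give $\Theta_j\le\frac12\Theta_j+Cbw_j$. ∎

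**Lemma 6.3.** *If $j$ is $\delta$-good and $\delta\le\min\{\delta_0,2^{-k-2}\}$, then*
$$E_{j+i}\le C\,2^{i/4}(u_j+1)\qquad\text{for }0\le i\le k .$$

*Proof.* For $4\delta r_j\le s\le\frac32r_j$, let $\Sigma_s=\Phi(\{|z|=s/r_j\})$. Let $\Omega_s\ni x$ be the domain it bounds, and put $I(s)=\int_{\Omega_s}|\rho|^2$.

The self-dual part $\rho^+=\frac R4\omega$ is bounded, and $\rho\wedge\rho=(2|\rho^+|^2-|\rho|^2)\,dg$. By Stokes' theorem,
$$I(s)\le\Big|\int_{\Sigma_s}a\wedge da\Big|+Cs^4 .$$
On the unit $S^3/\Gamma$, the Hodge Laplacian on coexact $1$-forms has first eigenvalue at least $4$. So the boundary term is at most $(\frac12+o(1))\,s\int_{\Sigma_s}|\iota^*\rho|^2$, where $\iota$ is the inclusion of $\Sigma_s$ and $o(1)\to0$ as $\delta_0\to0$.

Pointwise, $|\iota^*\rho^\pm|^2=\frac12|\rho^\pm|^2$. Since $\frac14<\frac27$, for small $\delta_0$ we obtain
$$I(s)\le\tfrac27\,sI'(s)+Cs^4 .$$
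At $s=\frac32r_j$ this gives $I(s)\le Cs^4(u_j^2+1)$. It also gives $(s^{-7/2}I)'\ge-Cs^{-1/2}$. Integrating from $\frac32r_{j+i}$ to $\frac32r_j$ proves the lemma. ∎

*Proof of part 4.* Let $j_0,\dots,j_1$ be consecutive $\delta$-good indices, where $\delta=\min\{\delta_0,2^{-k-2}\}$ and $k\ge2$ will be chosen below. Put
$$E_*=1+E_{j_0-2},\qquad Q=1+\max_{j_0-2\le j\le j_1}E_j .$$
We show that $Q\le C(k)E_*$. This is clear if $j_1-j_0<2k$, so assume otherwise.

First apply Lemma 6.2 to $\Theta=\mathrm{Rm}$ with $p=2$. By the Bianchi identities and (6.1), $H_j\le Cr_j^{1/2}\le Cw_j$. Hence $r_j^2|\mathrm{Rm}|\le Cw_j$ on $\mathcal A_j$.

Next apply it to $\Theta=\nabla\rho$ with $p=1$. By (6.2), $u_j+\Theta_j\le CQ$. Commuting derivatives gives
$$H_j\le Cr_j^2\sup_{\mathcal A_j}\big(|\mathrm{Rm}||\rho|+|\nabla^2R|\big)\le CQw_j .$$
Hence $r_j|\nabla\rho|\le CQw_j$ on $\mathcal A_j$.

By (6.2), $u_{j_0+k}\le C4^kE_*$. Integrating the bound for $\nabla\rho$ along radial segments, we get
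$$u_j\le C4^kE_*+C2^{-k/2}Q\qquad\text{for }j_0+k\le j\le j_1-k .$$
Lemma 6.3 now bounds $E_j$ for $j_0+k\le j\le j_1$. The inequality $E_{j+1}\le4E_j$ handles the smaller indices. Altogether,
$$Q\le C(k)E_*+C2^{-k/4}Q,$$
where the last constant $C$ is independent of $k$. Fix $k=k(A)$ so that $C2^{-k/4}\le\frac12$. Then $Q\le CE_*$.

Thus $1+E_j$ grows by at most a bounded factor along each string of good indices, whatever its length. It grows by a factor of at most $4$ at any other index. By Lemma 6.1 there are boundedly many strings and boundedly many other indices. So $\sup_jE_j\le C$, and $|\rho|(x)\le C$. ∎

## 7. The global theorems

**Proof of Theorem C.** By [JS1, Theorem 1.1], $|R|\le C/(T-t)$. For $t_0\ge2T/3$, put $\lambda^2=T-t_0$. By the monotonicity of $\mu$, the flows $\lambda^{-2}g_{t_0+\lambda^2t}$ lie in one class $\mathcal F(n,A)$. Theorem A and (F3) give the integral bound and the gradient bound.

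For the pointwise Ricci bound we use $g_t\le C(T-t)^{-C}g_0$, proved in [JS2, §3]. The scalar curvature bound gives $dg_t\ge c(T-t)^C\,dg_0$. Hence $N^{-1}g_0\le g_s\le Ng_0$ for $0\le s\le t$, with $N=C(T-t)^{-C}$.

Under such a bound, the estimates of Sherman–Weinkove [SW, Theorem 1.1] give $|\mathrm{Rm}|(\cdot,t)\le CN^C$ for $t\ge T/2$. So the rescaled flows satisfy $r_{\rm Rm}(\cdot,0)\ge c(T-t_0)^C$. Part 1 of Theorem A completes the proof. ∎

**Proof of Theorem B.** In the Fano case, the unnormalized flow satisfies $|R|\le C/(T-t)$ and $\mathrm{diam}\le C\sqrt{T-t}$ by Perelman's estimates [SeT]. Rescale as above and apply Theorem A.

Now let $K_X$ be nef and big. For $t\ge1$ the unnormalized flow satisfies $|R|\le C/t$ [Z], $\mathrm{diam}\le C\sqrt t$ [W18], and $\mathrm{Vol}\ge ct^n$. We need the entropy bound
$$\mu[g_t,\tau]\ge-C\qquad\text{for }0<\tau\le t/2.\tag{7.1}$$
Noncollapsing in this setting is due to B. Wang [W18]. We include a short derivation of (7.1).

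By [B20, Theorem 8.1], $|B(x,t,D\sqrt\tau)|\le Ce^{CD^2}e^{\mathcal N_{x,t}(\tau)}\tau^n$ for $D\ge1$, where $\mathcal N_{x,t}$ is the pointed Nash entropy. The diameter and volume bounds give $\mathcal N_{x,t}(t/2)\ge-C$ for all $x$. By monotonicity the same holds at smaller scales. The bound $K(x,t;\cdot,t-\tau)\le C\tau^{-n}e^{-\mathcal N_{x,t}(\tau)}$ of [B20, Theorem 7.1] then gives $K(x,t;\cdot,t-\tau)\le C\tau^{-n}$.

Take any smooth positive probability density at time $t$. Let $v_s=(4\pi(\tau+s))^{-n}e^{-f_s}$ be its conjugate heat evolution at time $t-s$. Put $\mathcal N(s)=\int f_sv_s\,dg_{t-s}-n$ and $\mathcal W(s)=\mathcal W[g_{t-s},f_s,\tau+s]$. Then $((\tau+s)\mathcal N)'=\mathcal W$, and $\mathcal W$ is nonincreasing. Therefore
$$\mathcal W(0)\ge2\mathcal N(\tau)-\mathcal N(0).$$
Also $\mathcal W(0)\ge\mathcal N(0)-C$, because $\tau R\ge-C$. Finally $\mathcal N(\tau)\ge-C$, because $v_\tau\le C\tau^{-n}$. Adding the two lower bounds for $\mathcal W(0)$ proves (7.1).

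For $t_0\ge2$ and $\lambda^2=t_0/10$, the flows $\tilde g_t=\lambda^{-2}g_{t_0+\lambda^2t}$ thus lie in one class $\mathcal F(n,A)$ and have bounded diameter. Theorem A gives all the uniform bounds.

It remains to prove convergence. The normalized flow has uniformly bounded volume form, and converges locally smoothly on a dense Zariski open set to a Kähler–Einstein metric [Ts, TZh]. So $\mathrm{Ric}(\omega)+\omega\to0$ in measure. By the $L^{p+1}$ bound, it tends to zero in $L^p$.

For the flows $\tilde g_t$, this says that $\mathrm{Ric}-\kappa(t)\tilde g_t\to0$ in every $L^p$ as $t_0\to\infty$, uniformly for $t\in[-1,0]$, where $\kappa(t)=-1/(20+2t)$. The function $h=R-2n\kappa$ satisfies $\Box h=2|\mathrm{Ric}|^2-4n\kappa^2$. Hence $[h]+[\Box h]\to0$, and (5.3) gives the $C^1$ convergence. ∎
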